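\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\HF}{\widehat{HF}}
\newcommand{\HFK}{\widehat{HFK}}
\newcommand{\CFA}{\widehat{CFA}}
\newcommand{\chat}{\widehat c}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\lra}{\longrightarrow}

\title{Dual contact classes and gluing along incompressible tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every irreducible toroidal rational homology sphere carries, for at least one of its two orientations, a contact structure with non-zero Ozsv\'ath--Szab\'o invariant. To this end we construct, on any taut sutured manifold, a positive and a negative contact structure whose sutured Floer classes pair non-trivially. We then derive two gluing theorems for these classes along a torus, and show that one of the two always applies.
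\end{abstract}
\maketitle

\section{Introduction}

Ozsv\'ath and Szab\'o (\cite{OS-contact}) assign to a positive contact structure $\xi$ on a closed oriented three-manifold $Y$ a class $\chat(\xi)\in\HF(-Y)$. This class vanishes if $\xi$ is overtwisted, and is non-zero if $\xi$ is Stein fillable. The existence problem for tight contact structures thus has a stronger form: which three-manifolds carry a contact structure with non-zero invariant? Throughout the paper the coefficients are in $\Z/2\Z$.

For an irreducible manifold with $b_1>0$, the theorems of Gabai and of Eliashberg and Thurston (\cite{Gabai,ET}) give contact structures whose invariants are non-zero with twisted coefficients (\cite{OS-genus}). We therefore concentrate on rational homology spheres. A Seifert fibered space is Stein fillable for at least one orientation, by Gompf (\cite{Gompf}), and Lisca and Stipsicz (\cite{LS-Seifert}) determined when the other orientation has a tight structure. Recently Li, Wan and Zhou (\cite{LWZ}) found non-zero invariants on all negative surgeries on knots in $S^3$.

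Irreducible toroidal manifolds carry infinitely many tight contact structures, by Colin (\cite{Colin}) and by Honda, Kazez and Mati\'c (\cite{HKM-convex}). These families are produced by inserting Giroux torsion along the torus, and Giroux torsion forces the invariant to vanish (\cite{GHV}). Taut foliations cannot fill this gap in general, since many toroidal manifolds are L-spaces. Our main result is the following.

\begin{thm}\label{thm:main}
Suppose that $Y$ is an irreducible rational homology sphere which contains an incompressible torus. Then at least one of $Y$ and $-Y$ carries a positive contact structure $\xi$ with $\chat(\xi)\neq0$. In particular, $\xi$ is tight and has no Giroux torsion.
\end{thm}

There is no hypothesis on the two sides of the torus or on the gluing map. We do not know whether the conclusion always holds for both orientations. Combining the theorem with geometrization and Gompf's result, we obtain:

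\begin{cor}
Let $Y$ be an irreducible rational homology sphere. If $\chat(\xi)=0$ for every positive contact structure $\xi$ on $Y$ and on $-Y$, then $Y$ is hyperbolic.
\end{cor}

The proof plays the two orientations against each other. The contact classes of a positive and a negative contact structure on a sutured manifold lie in dual vector spaces. Honda, Kazez and Mati\'c (\cite{HKM-EH}) showed that a sutured hierarchy produces a non-zero class in either space. We will need more.

\begin{thm}\label{thm:dual-intro}
Every taut balanced sutured manifold carries a positive contact structure $\xi^+$ and a negative contact structure $\xi^-$ with
$$\langle EH(\xi^-),EH(\xi^+)\rangle=1.$$
\end{thm}

This is a sutured counterpart of the pairing which F.~Lin (\cite{Lin}) found between the two contact classes of a taut foliation on a closed manifold.

Now write $Y=M_1\cup_TM_2$, where $T$ is the incompressible torus, and let $\lambda_i$ be the rational longitude of $M_i$. From theorem~\ref{thm:dual-intro} we extract a positive contact structure on $M_i$ whose dividing curves have slope $\lambda_i$. We may turn these curves by attaching collars. The slopes which $M_1$ sweeps out in turning from $\lambda_1$ to $\lambda_2$ form a closed arc $A$, and $M_2$ sweeps out the same arc in turning from $\lambda_2$ to $\lambda_1$. We call a slope $t$ \emph{persistent} for $M_i$ if the contact class is still non-zero after turning first to $t$ and then through one more half-turn. Theorem~\ref{thm:main} follows from two gluing theorems.

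\begin{thm}\label{thm:I-intro}
If some slope in $A$ is persistent for both $M_1$ and $M_2$, then $Y$ carries a positive contact structure with non-zero invariant.
\end{thm}

\begin{thm}\label{thm:II-intro}
Suppose that $\lambda_1$ is not persistent for $M_2$, and that some slope in the interior of $A$ is not persistent for $M_1$. Then $-Y$ carries a positive contact structure with non-zero invariant.
\end{thm}

Several ideas in the proofs come from earlier work. We regard a torus gluing as a surgery on a connected sum of knots, as J.~and S.~Rasmussen do in \cite{RR}. Theorem~\ref{thm:I-intro} is a Floer theoretic relative of the construction of foliations for composite knots by Delman and Roberts (\cite{DR}). Half-turn maps were used in instanton homology by Baldwin and Sivek (\cite{BS-trefoil}) and by Li and Ye (\cite{LY}). Their description in bordered Floer homology, on which we rely, is due to Min and Varvarezos (\cite{MV}).

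\section{Contact layers and sutured Floer homology}\label{sec:layers}

We describe a balanced sutured manifold $N$ by the splitting $\partial N=R_+\cup R_-$, and write $-N$ for the oppositely oriented manifold with the same regions $R_\pm$. Put
$$\Gamma^+(N)=SFH(-N),\qquad \Gamma^-(N)=SFH(N).$$
Reversing the orientation of a Heegaard surface gives a perfect pairing $\langle\cdot,\cdot\rangle$ between $\Gamma^-(N)$ and $\Gamma^+(N)$, which respects relative $\mathrm{Spin}^c$ structures. All contact structures are co-oriented, and $\partial N$ is convex with positive and negative regions $R_\pm$. A positive structure has a class $EH\in\Gamma^+(N)$, and a negative one has a class $EH\in\Gamma^-(N)$. We call these \emph{contact classes}. Every statement about positive structures has a mirror statement about negative ones.

We recall the formal properties from \cite{HKM-EH,HKM-TQFT,J-cob,JZ}. If $N'$ lies in the interior of $N$, a contact structure on the region between them, with no isolated components, induces a gluing map $\Gamma^+(N')\to\Gamma^+(N)$. These maps are functorial, they take contact classes to the corresponding contact classes, and they vanish if the added structure is overtwisted. A contact one-handle induces an isomorphism which preserves the pairing. Surgery on a framed link in the interior induces a map which commutes with gluing maps, and whose transpose is the map of the dual surgery on the mirror. The map of a contact $(+1)$-surgery preserves contact classes. Finally, $EH$ vanishes if it vanishes on a codimension zero submanifold with convex boundary, and its vanishing does not depend on the co-orientation.

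Suppose that $\partial M$ is a torus. For a slope $t$, let $\Gamma^\pm_t(M)$ denote the groups of $M$ with two sutures of slope $t$. Slopes of sutures are always rational. Parametrize the rays in $H_1(\partial M;\R)$ by an angle $\theta$, so that $\theta+\pi$ is the opposite ray. We let $\theta$ increase in the sense in which a positive contact structure turns as one moves outward through a collar. For angles $a<b$ of rational rays, let $L[a,b]$ be $T^2\times[a,b]$ with the $T^2$-invariant positive structure whose characteristic foliation on $T^2\times\{\theta\}$ has direction $\theta$. Its two ends are perturbed to be convex, each with two dividing curves. We say that this \emph{layer} starts at $a$ and ends at $b$, and use the same symbol for its gluing map.

By Honda's classification (\cite{Honda1}), the basic slices are the layers $L[a,b]$ for which $b-a<\pi$ and the two slopes have distance one. Moreover, exactly two tight structures on $T^2\times I$ turn through a half-turn from the slope $t$ to itself, with two dividing curves at each end. If $t$ is oriented and has angle $0$, their gluing maps are
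$$D_+=L[0,\pi],\quad D_-=L[\pi,2\pi]\ :\ \Gamma_t^+(M)\lra\Gamma_t^+(M).$$
A layer which ends at $t$, followed by the half-turn which starts at $-t$, is overtwisted. Thus
\begin{equation}\label{eq:OT}
D_-\circ L[a,0]=0\quad(a<0),\qquad D_+\circ L[a,\pi]=0\quad(a<\pi).
\end{equation}

Let $K_t$ be the core of the Dehn filling $M(t)$, so that $\Gamma_t^+(M)=\HFK(-M(t),K_t)$. On this group we have the basepoint maps $\Phi$ and $\Psi$, which count the disks crossing one basepoint once and missing the other. They commute, they square to zero, and they shift the Alexander grading by one in opposite directions (\cite{Sarkar,Zemke}).

\begin{prop}\label{prop:bordered}
\begin{enumerate}
\item The maps $D_+,D_-$ are $\Phi,\Psi$, in some order.
\item The transpose of $L[a,b]$ is the gluing map of a negative layer $L^*[a,b]$, which is $T^2$-invariant away from its ends and passes through the same slopes in the reverse order. This layer does not depend on $M$.
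\end{enumerate}
\end{prop}

\begin{proof}
We use the following result of Min and Varvarezos (\cite{MV}), which builds on the work of Zarev and of Leigon and Salmoiraghi (\cite{LeS}). For any parametrization of $\partial M$, the homologies of the two idempotent summands of $\CFA(-M)$ are the groups $\Gamma^+(M)$ of the two parametrizing slopes. The operations $m_2(\cdot,\rho_1)$ and $m_2(\cdot,\rho_3)$ are the gluing maps of the two basic slices from the first slope to the second, and $m_2(\cdot,\rho_{12})$ is the gluing map of a half-turn.

Pairing with the doubly pointed solid torus (\cite[Chapter 11]{LOT}) shows that $m_2(\cdot,\rho_{12})$ is the coefficient of $U$ in the differential of $CFK^-(-M(t),K_t)$. So it is a basepoint map. Changing the parametrization by $-\mathrm{Id}$ interchanges the two half-turns, and also the two basepoints. This proves (1).

The mirror of a bordered diagram gives the dual module over the opposite algebra (\cite{LOT-mor}). Hence the transpose of the map of a positive basic slice is the map of a negative basic slice with the ends interchanged. Its oriented directions are either the same or all reversed. The choice depends only on the algebra, and it is the same for all basic slices, since $SL_2(\Z)$ permutes them transitively. Factoring $L[a,b]$ into basic slices gives (2).
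\end{proof}

In particular, the two negative half-turns induce the transposes $D_+^*$ and $D_-^*$.

\section{Construction of the dual classes}

A decomposing surface $S\subset N$ is \emph{good} if it has no closed components and each component of $\partial S$ meets both $R_+$ and $R_-$. Suppose that decomposing along $S$ gives a balanced sutured manifold $N'$. Juh\'asz (\cite[Theorem 1.3]{J-dec}) showed that the part of $SFH(N)$ in the $\mathrm{Spin}^c$ structures which are outer with respect to $S$ is isomorphic to $SFH(N')$. A contact structure of either sign on $N'$ may be glued up to one on $N$, in which $S$ is convex and has boundary-parallel dividing set. The associated gluing maps
$$\iota^\pm:\Gamma^\pm(N')\lra\Gamma^\pm(N)$$
are injections onto the outer summands (\cite[Section 6]{HKM-EH}, \cite[Theorem 1.3]{HKM-TQFT}). The two maps are constructed from different Heegaard diagrams, so their compatibility with the pairing requires an argument.

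\begin{lem}\label{lem:pairing}
If $x\in\Gamma^+(N')$ is a contact class and $f\in\Gamma^-(N')$, then
$$\langle\iota^-f,\iota^+x\rangle=\langle f,x\rangle.$$
\end{lem}

\begin{proof}
If $N'$ is a product, its groups have rank one, and we denote their generators by $1$. The two outer summands are then dual spaces of rank one, generated by $\iota^\pm1$. Thus $\langle\iota^-1,\iota^+1\rangle=1$.

In general, write $x=EH(\xi)$. A partial open book presents $\xi$ as a product sutured manifold with contact two-handles attached (\cite{HKM-EH}). Up to adding a contact one-handle, attaching a contact two-handle is the same as performing a contact $(+1)$-surgery (\cite{BS-contact,JZ}). So after adding one-handles to $N'$, the structure $\xi$ is obtained from a product $\Pi'$ by contact $(+1)$-surgery on a link.

Since $S$ is good, each suture of $N'$ contains an arc of a suture of $N$. Slide the feet of the one-handles into these arcs, and add the same handles to $N$. This changes neither side of the formula. We may therefore assume that $x=W'(1)$, where $W':\Gamma^+(\Pi')\to\Gamma^+(N')$ is a surgery map.

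We have $\partial\Pi'=\partial N'$, so $\Pi'$ may be glued up along $S$ to a sutured manifold $\Pi$. The same link defines a map $W:\Gamma^+(\Pi)\to\Gamma^+(N)$. Surgery maps commute with gluing maps, so $\iota^+W'=W\iota^+$ and $W^*\iota^-=\iota^-W'^*$. Hence
$$\langle\iota^-f,\iota^+W'1\rangle
=\langle W^*\iota^-f,\iota^+1\rangle
=\langle\iota^-W'^*f,\iota^+1\rangle
=\langle W'^*f,1\rangle=\langle f,x\rangle,$$
where the third equality is the product case.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:dual-intro}]
A taut balanced sutured manifold has a hierarchy which ends in a product, and the decomposing surfaces may be taken to be good (\cite{Gabai}, \cite[Theorem 8.2 and Lemma 4.5]{J-dec}). The two tight structures on the product have classes which pair to $1$. Glue them up along the hierarchy, and apply lemma~\ref{lem:pairing} at each step.
\end{proof}

By a \emph{knot manifold} we will mean an irreducible rational homology solid torus with incompressible boundary.

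\begin{thm}\label{thm:longitude}
Let $M$ be a knot manifold. Give its rational longitude $\lambda$ either orientation. There are contact classes $x\in\Gamma_\lambda^+(M)$ and $f\in\Gamma^-_\lambda(M)$ with
$$\langle f,D_+x\rangle=1.$$
The contact structures for the two orientations of $\lambda$ may be chosen to differ only by their co-orientations.
\end{thm}

\begin{proof}
Put two sutures of some slope $t\neq\lambda$ on $\partial M$. Choose a taut surface $F$ generating $H_2(M,\partial M)$, whose boundary consists of coherently oriented curves of slope $\lambda$ meeting the sutures minimally. Decomposing along $F$ gives a taut sutured manifold. We may thus run the preceding proof with $F$ as the first surface. We obtain tight structures $\xi^\pm$ whose classes pair to $1$, and for which $F$ is convex with boundary-parallel dividing set.

No component of $F$ is a disk. Let $c\subset F$ be a curve which is parallel to a boundary component and misses the dividing set. If the component of $F$ containing $c$ has other boundary components, then $c$ is non-isolating. Otherwise $c$ cuts off a subsurface of positive genus, and becomes non-isolating after folding along a non-separating curve in this subsurface. In either case, Legendrian realization (\cite{Honda1}) makes $c$ Legendrian with twisting zero.

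Take a boundary-parallel torus through $c$ and make it convex relative to $c$. Its dividing curves miss $c$, so they have slope $\lambda$. By the factorization theorems of \cite{Honda1}, each of $\xi^\pm$ then contains a boundary-parallel convex torus with exactly two dividing curves of slope $\lambda$, such that the collar outside it is minimally twisting. Let $x$ and $f$ be the classes of the parts inside these two tori.

Factor the collar of $\xi^-$ into basic slices, and transpose them by proposition~\ref{prop:bordered}. We find that
$$1=\langle EH(\xi^-),EH(\xi^+)\rangle=\langle f,Qx\rangle,$$
where $Q$ is the gluing map of a positive structure on $T^2\times I$ which turns from $\lambda$ to $t$, and then on to $\lambda$, through one half-turn in total. As $Q\neq0$, this structure is tight. So $Q=D_+$ for one of the orientations of $\lambda$.

Finally, repeat the construction with $R_+$ and $R_-$ interchanged and with all co-orientations reversed, both of the surfaces and of the contact structures. This reverses the directions in the collar of $\xi^+$, and so replaces $Q$ by the other half-turn.
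\end{proof}

We fix such classes for each knot manifold. Measuring angles from the oriented longitude, put
$$x(\theta)=L[0,\theta]\,x\quad(\theta\geq0),\qquad f(\theta)=L^*[\theta,\pi]\,f\quad(\theta\leq\pi),$$
with $x(0)=x$ and $f(\pi)=f$. These are contact classes, and
\begin{equation}\label{eq:pair}
\langle f(\theta),x(\theta)\rangle=1\qquad\text{for }0\leq\theta\leq\pi.
\end{equation}
A slope with angle $\theta\in[0,\pi)$ is called \emph{persistent} for $M$ if $x(\theta+\pi)\neq0$. This does not depend on the orientation of $\lambda$. By (\ref{eq:pair}), the slope $\lambda$ is always persistent for $M$.

\section{Basic properties}

In this section we give a criterion for passing from sutured classes to closed manifolds, and a product rule for the half-turn maps.

Let $X$ be a rational homology solid torus, and let $y\in\Gamma_t^+(X)$ be a contact class, where $t$ is oriented and has angle $0$. Write $y(\theta)=L[0,\theta]\,y$. Suppose that the slope $\alpha$ has angle $a\in(0,\pi)$. Leave the outer end of $L[0,a]$ unperturbed, and collapse the leaves of its characteristic foliation. This gives a contact structure $\xi_\alpha$ on $X(\alpha)$, in which the core $K_\alpha$ is transverse. We need two known facts about these structures.

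\smallskip
\noindent(F1) There is a class in $HFK^-(-X(\alpha),K_\alpha)$, namely the transverse invariant of $K_\alpha$, which maps to $\chat(\xi_\alpha)$ on setting $U=1$ and to $y(a)$ on setting $U=0$ (\cite{LOSS,SV,EVZ}).

\smallskip
\noindent(F2) Suppose that $\alpha'$ has distance one from $\alpha$ and has angle in $(a,\pi)$. If $\chat(\xi_\alpha)=0$ then $\chat(\xi_{\alpha'})=0$. Indeed, $\xi_{\alpha'}$ is an integral inadmissible transverse surgery on $K_\alpha$, that is, a positive integral contact surgery on a Legendrian approximation (\cite{Conway}). So $\chat(\xi_{\alpha'})$ is the image of $\chat(\xi_\alpha)$ under a cobordism map (\cite{Baldwin,LS-transverse,MT}).

\smallskip
These results were first stated for null-homologous knots. For the rationally null-homologous setting see \cite{Wan} and \cite[Section 3]{LWZ}.

\begin{lem}\label{lem:fill}
Let $\mu$ be a slope with angle $b\in(0,\pi)$ which is not the rational longitude of $X$. Let $\mu_n$ be distinct slopes at distance one from $\mu$, whose angles $b_n$ decrease to $b$. The following hold for all large $n$.
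\begin{enumerate}
\item Any composition of two half-turn maps on $\Gamma^+_{\mu_n}(X)$ is zero.
\item If $y(b_n)\notin\im D_++\im D_-$, then $\chat(\xi_\mu)\neq0$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix a surface $F$ generating $H_2(X,\partial X)$. By the adjunction inequality (see \cite[Theorem 2.2]{NW}), the Alexander gradings which occur in $\HFK(-X(\mu_n),K_{\mu_n})$ lie in an interval of length at most
$$1+\frac{\chi_-(F)}{|\partial F\cdot\mu_n|}.$$
Since $\partial F\cdot\mu\neq0$, the denominator tends to infinity. So the length is less than $2$ for large $n$. Every homogeneous element is then killed by $\Phi$ or by $\Psi$. As these maps commute and square to zero, (1) follows from proposition~\ref{prop:bordered}.

For the same reason, the differential in a reduced model of $CFK^-$ is exactly $U\Phi$. Hence setting $U=0$ sends every $U$-torsion class into $\im\Phi$. If $\chat(\xi_\mu)=0$, then $\chat(\xi_{\mu_n})=0$ by (F2). The class in (F1) is then $U$-torsion, so $y(b_n)\in\im\Phi$. This proves (2).
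\end{proof}

Next let $Y=M_1\cup_TM_2$ be a rational homology sphere, and let $t$ be an oriented slope on $T$. Remove a neighborhood of a curve of slope $t$ on $T$. The result is a rational homology solid torus
$$X=M_1\cup(P\times S^1)\cup M_2,$$
where $P$ is a pair of pants and the circle factor is $t$. We number the components of $\partial P$ so that $\partial_1$ and $\partial_2$ correspond to $M_1$ and $M_2$, and $\partial_3$ to $\partial X$. We have $Y=X(\mu)$ for a slope $\mu$ at distance one from $t$. It is not the rational longitude of $X$. On each of the three tori we define $D_\pm$ using the oriented slope $t$.

A contact structure which is invariant in the direction $t$ is described by a dividing set on the base surface, which separates a positive region from a negative one. For a layer, the base is an annulus. Each interior torus of slope $t$ gives a closed dividing curve, and each convex end of slope $t$ gives one boundary-parallel arc. We name the regions so that in the half-turn $D_+$ the two arcs cut off positive half-disks from a negative annulus.

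Consider the vertical annulus in $P\times S^1$ which separates $M_1$ from $M_2$, and has one boundary component in each of $R_\pm(X)$. Orient it, and make it good by finger moves (\cite[Lemma 4.5]{J-dec}). Decomposing along it gives $M_1\sqcup M_2$ with sutures of slope $t$. We denote the corresponding injections $\iota^\pm$ by
$$G^\pm:\Gamma_t^\pm(M_1)\otimes\Gamma_t^\pm(M_2)\lra\Gamma^\pm_t(X).$$

\begin{lem}\label{lem:Leibniz}
The map $G^+$ is induced by an $S^1$-invariant structure on $P\times S^1$ whose dividing set consists of three arcs, one joining each pair of boundary components. If $u$ and $v$ are contact classes, then
$$D_\pm G^+(u\otimes v)=G^+(D_\pm u\otimes v+u\otimes D_\pm v).$$
The same statements hold for $G^-$ and $D_\pm^*$.
\end{lem}

\begin{proof}
The structure on $P\times S^1$ which induces $G^+$ does not depend on $M_1$ and $M_2$. Take these for a moment to be solid tori with longitudinal sutures. Since $G^+$ is injective, the structure is tight and remains tight after the solid tori are attached. By \cite[Section 4.3]{Honda2} it is isotopic to an $S^1$-invariant structure. Each solid torus caps off the base by a disk containing one dividing arc, and the resulting disk can have no closed dividing curve. This excludes closed dividing curves in $P$, arcs from $\partial_1$ or $\partial_2$ to itself, and a pair of arcs from $\partial_1$ to $\partial_2$. Only the stated configuration remains. It cuts $P$ into a positive hexagon $H_+$ and a negative hexagon $H_-$.

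Attach the half-turn $D_+$ along $\partial_j$, for $j=1$, $2$ or $3$. The positive region becomes the union of a half-disk on $\partial_j$ and a band which joins the other two boundary components inside $H_+$. These three dividing sets agree outside a disk $B$ in the interior of $P$. On $B$ they are the three configurations of three parallel chords. The corresponding contact classes on $B\times S^1$ add up to zero, by the bypass relation of \cite[Section 7]{HKM-TQFT}. Applying the gluing map of $B\times S^1\subset X$ gives the formula for $D_+$. The formula for $D_-$ follows in the same way from $H_-$.
\end{proof}

\section{Gluing along the torus I}

From now on $Y$ is an irreducible rational homology sphere and $T$ is an incompressible torus. Then $T$ separates $Y$ into two knot manifolds $M_1$ and $M_2$, and their rational longitudes $\lambda_1$ and $\lambda_2$ are distinct. We write $x_i(\theta)$ and $f_i(\theta)$ for the classes of $M_i$.

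Let $A$ be the closed arc of slopes through which the positive layers on $\partial M_1$ turn in going from $\lambda_1$ to $\lambda_2$. Since $M_1$ and $M_2$ induce opposite orientations on $T$, the positive layers on $\partial M_2$ turn through the same arc in going from $\lambda_2$ to $\lambda_1$.

\begin{thm}\label{thm:I}
If some slope $t\in A$ is persistent for both $M_1$ and $M_2$, then $Y$ carries a positive contact structure with non-zero invariant.
\end{thm}

\begin{proof}
By symmetry we may assume that $t\neq\lambda_2$. Orient $t$, and form the manifold $X$ as above. Orient $\lambda_1$ so that $t$ has angle $\theta_1\in[0,\pi)$ on $\partial M_1$. Orient $\lambda_2$ so that $-t$ has angle $\theta_2\in(0,\pi)$ on $\partial M_2$. Put $u=x_1(\theta_1)$ and $v=x_2(\theta_2)$. Persistence and (\ref{eq:OT}) give
$$D_+u\neq0,\qquad D_-v\neq0,\qquad D_+v=0.$$
Since $D_-^2=0$, the classes $v$ and $D_-v$ are linearly independent. Let $y=G^+(u\otimes v)$. Two applications of lemma~\ref{lem:Leibniz} show that
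$$y(2\pi)=D_-D_+y=G^+\big(D_-D_+u\otimes v+D_+u\otimes D_-v\big).$$
This is non-zero, because $G^+$ is injective.

Now apply lemma~\ref{lem:fill} to $y$ and to the slope $\mu$ with $X(\mu)=Y$. As $b_n+\pi<2\pi$, we have $y(b_n+\pi)\neq0$. In other words, one of the half-turn maps is non-zero on $y(b_n)$. For large $n$, part (1) of the lemma then shows that $y(b_n)$ is not in the sum of the images of the half-turn maps. By part (2), $\chat(\xi_\mu)\neq0$.
\end{proof}

\section{Gluing along the torus II}

We turn to the opposite situation, in which the positive classes die early. Here their vanishing is what shows that a negative class survives.

\begin{thm}\label{thm:II}
Suppose that $\lambda_1$ is not persistent for $M_2$, and that some slope in the interior of $A$ is not persistent for $M_1$. Then $Y$ carries a negative contact structure with non-zero invariant.
\end{thm}

\begin{proof}
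Orient $t=\lambda_1$ and form the manifold $X$. Orient $\lambda_2$ so that $t$ has angle $\varphi\in(0,\pi)$ on $\partial M_2$. Consider the contact classes
$$y=G^+\big(x_1(0)\otimes x_2(\varphi)\big),\qquad g=G^-\big(f_1(\pi)\otimes f_2(\varphi)\big).$$
We measure angles on $\partial X$ from $t$, and put $y(\theta)=L[0,\theta]\,y$ and $g(\theta)=L^*[\theta,\pi]\,g$.

The negative layer which defines $f_2(\varphi)$ is continued by $D_-^*$, so $D_+^*f_2(\varphi)=0$ by the mirror of (\ref{eq:OT}). Lemma~\ref{lem:Leibniz} gives
$$g(0)=D_+^*g=G^-\big(f_1(0)\otimes f_2(\varphi)\big).$$
By lemma~\ref{lem:pairing} and (\ref{eq:pair}), we have $\langle g(0),y\rangle=1$. Transposing layers, we obtain
\begin{equation}\label{eq:pairX}
\langle g(\theta),y(\theta)\rangle=1\qquad\text{for }0\leq\theta\leq\pi.
\end{equation}
On the other hand $D_+x_2(\varphi)=0$, since $t$ is not persistent for $M_2$. So lemma~\ref{lem:Leibniz} also gives
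\begin{equation}\label{eq:ypi}
y(\pi)=G^+\big(x_1(\pi)\otimes x_2(\varphi)\big).
\end{equation}

We need coordinates for the slopes. Trivialize $P\times S^1$ so that $\partial_3\times\{pt\}=\mu$. Orient $\partial_3$ as the boundary of $P$, and give $\partial_1$ and $\partial_2$ the orientation opposite to the boundary orientation. On each of the three tori, let $s\in\R$ denote the slope of $[\partial_j]+s\,t$. Positive layers decrease $s$ as we move outward. In $Y$, the slope $s$ on $\partial M_1$ is identified with the slope $-s$ on $\partial M_2$.

Let $\vartheta$ be the circle coordinate, of period one, and consider a form $d\vartheta+\beta$, where $\beta$ is a one-form on $P$. By Stokes' theorem, the slopes $s_j$ of its characteristic foliations on the three tori satisfy
$$\int_Pd\beta=s_1+s_2-s_3.$$
Whenever $s_1+s_2>s_3$ we may therefore choose $\beta$ with $d\beta>0$, with these boundary slopes, and of standard form near $\partial P$. This defines a positive contact structure $H(s_1,s_2,s_3)$ on $P\times S^1$ with empty dividing set.

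Let $\ell$ be the coordinate of $\lambda_2$ on $\partial M_2$. On $\partial M_1$ the interior of $A$ is then $\{s>-\ell\}$. By hypothesis some slope $a>-\ell$ is not persistent for $M_1$. On $\partial X$, let $\mu_n$ be the slope $1/n$, and let $b_n\in(0,\pi)$ be its angle. We claim that
\begin{equation}\label{eq:vanish}
y(b_n+\pi)=0\qquad\text{whenever }\ 0<1/n<a+\ell.
\end{equation}

To see this, choose $s_1<a$, $s_2<\ell$ and $s_3$ with
$$1/n<s_3<s_1+s_2.$$
By (\ref{eq:ypi}), $y(b_n+\pi)$ is the class of a contact structure $\zeta$ on $X$. It is assembled from the structures defining $x_1(\pi)$ and $x_2(\varphi)$, the structure of lemma~\ref{lem:Leibniz}, and the layer $L[\pi,b_n+\pi]$. We select three linearly foliated tori in $\zeta$:
\begin{itemize}
\item any torus $T_1$ inside the half-turn attached to $M_1$;
\item the torus $T_2$ of slope $s_2$ in the layer attached to $M_2$;
\item the torus $T_3$ of slope $s_3$ in the last layer.
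\end{itemize}
They bound a copy of $P\times S^1$ on which $\zeta$ is $S^1$-invariant.

Let us read off its dividing set. The annulus next to $T_1$ is negative, and a positive half-disk caps off $H_+$ on that side. The annuli next to $T_2$ and $T_3$ are positive, and negative half-disks cap off $H_-$ on those two sides. The negative region is thus a collar of $\partial_1$, and the dividing set is a single curve parallel to $\partial_1$.

There is a second $S^1$-invariant structure on this region with the same dividing set and the same germ along the boundary. Starting from $T_1$, continue to turn $T^2$-invariantly past the slope $t$ until the slope $s_1$ is reached, and fill in the rest with $H(s_1,s_2,s_3)$. The two structures are isotopic relative to the boundary, by Lutz's argument (\cite{Lutz}). Namely, after an equivariant isotopy and a rescaling they have contact forms $h\,d\vartheta+\beta$ and $h\,d\vartheta+\beta'$ with the same function $h$, which agree near the boundary. The contact condition is linear in $\beta$, so Gray's theorem applies to the segment joining these forms.

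Hence $\zeta$ contains the structure on $M_1$ which defines $x_1(0)$, turned through a half-turn and then on to the slope $s_1<a$. In particular it contains this structure turned to $a$ and then through a half-turn. The contact class of the latter is zero, because $a$ is not persistent for $M_1$. This proves (\ref{eq:vanish}).

Fix a large $n$. One of the two half-turn maps on $\Gamma^+_{\mu_n}(X)$ kills $y(b_n)$ by (\ref{eq:vanish}), and the other kills it by (\ref{eq:OT}). So $y(b_n)$ pairs trivially with $\im D_+^*+\im D_-^*$. By (\ref{eq:pairX}),
$$g(b_n)\notin\im D_+^*+\im D_-^*.$$
The negative layers attached to $g$ increase $s$, so they reach $\mu=0$ before $\mu_n=1/n$. The mirror of lemma~\ref{lem:fill} therefore applies to $g$, and gives a negative contact structure on $X(\mu)=Y$ with non-zero invariant.
\end{proof}

A negative contact structure on $Y$ is a positive one on $-Y$, so theorems~\ref{thm:I-intro} and~\ref{thm:II-intro} are both established. It remains to see that one of them applies.

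\begin{proof}[Proof of theorem~\ref{thm:main}]
If some slope in $A$ is persistent for both pieces, we use theorem~\ref{thm:I}. Suppose that there is no such slope. Since $\lambda_i$ is persistent for $M_i$, the slope $\lambda_1$ is not persistent for $M_2$, and $\lambda_2$ is not persistent for $M_1$. Choose any rational slope in the interior of $A$. It fails to be persistent for one of the two pieces, and we may number the pieces so that this one is $M_1$. Then theorem~\ref{thm:II} applies. The last assertion follows from \cite{OS-contact} and \cite{GHV}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Baldwin} Baldwin, J., Capping off open books and the Ozsv\'ath--Szab\'o contact invariant, \emph{J. Symplectic Geom.} 11 (2013).

\bibitem{BS-contact} Baldwin, J., Sivek, S., A contact invariant in sutured monopole homology, \emph{Forum Math. Sigma} 4 (2016).

\bibitem{BS-trefoil} Baldwin, J., Sivek, S., Khovanov homology detects the trefoils, \emph{Duke Math. J.} 171 (2022).

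\bibitem{Colin} Colin, V., Une infinit\'e de structures de contact tendues sur les vari\'et\'es toro\"idales, \emph{Comment. Math. Helv.} 76 (2001).

\bibitem{Conway} Conway, J., Transverse surgery on knots in contact 3-manifolds, \emph{Trans. Amer. Math. Soc.} 372 (2019).

\bibitem{DR} Delman, C., Roberts, R., Persistently foliar composite knots, \emph{Algebr. Geom. Topol.} 21 (2021).

\bibitem{ET} Eliashberg, Y., Thurston, W., \emph{Confoliations}, University Lecture Series 13, Amer. Math. Soc., 1998.

\bibitem{EVZ} Etnyre, J., Vela-Vick, D. S., Zarev, R., Sutured Floer homology and invariants of Legendrian and transverse knots, \emph{Geom. Topol.} 21 (2017).

\bibitem{Gabai} Gabai, D., Foliations and the topology of 3-manifolds, \emph{J. Differential Geom.} 18 (1983).

\bibitem{GHV} Ghiggini, P., Honda, K., Van Horn-Morris, J., The vanishing of the contact invariant in the presence of torsion, \emph{preprint}, arXiv:0706.1602.

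\bibitem{Gompf} Gompf, R., Handlebody construction of Stein surfaces, \emph{Ann. of Math.} 148 (1998).

\bibitem{Honda1} Honda, K., On the classification of tight contact structures I, \emph{Geom. Topol.} 4 (2000).

\bibitem{Honda2} Honda, K., On the classification of tight contact structures II, \emph{J. Differential Geom.} 55 (2000).

\bibitem{HKM-convex} Honda, K., Kazez, W., Mati\'c, G., Convex decomposition theory, \emph{Int. Math. Res. Not.} (2002).

\bibitem{HKM-EH} Honda, K., Kazez, W., Mati\'c, G., The contact invariant in sutured Floer homology, \emph{Invent. Math.} 176 (2009).

\bibitem{HKM-TQFT} Honda, K., Kazez, W., Mati\'c, G., Contact structures, sutured Floer homology and TQFT, \emph{preprint}, arXiv:0807.2431.

\bibitem{J-dec} Juh\'asz, A., Floer homology and surface decompositions, \emph{Geom. Topol.} 12 (2008).

\bibitem{J-cob} Juh\'asz, A., Cobordisms of sutured manifolds and the functoriality of link Floer homology, \emph{Adv. Math.} 299 (2016).

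\bibitem{JZ} Juh\'asz, A., Zemke, I., Contact handles, duality, and sutured Floer homology, \emph{Geom. Topol.} 24 (2020).

\bibitem{LeS} Leigon, R., Salmoiraghi, F., Equivalence of contact gluing maps in sutured Floer homology, \emph{preprint}, 2020.

\bibitem{LWZ} Li, Z., Wan, S., Zhou, H., Surgeries on knots and tight contact structures, \emph{preprint}, arXiv:2510.05294.

\bibitem{LY} Li, Z., Ye, F., $SU(2)$ representations and a large surgery formula, \emph{preprint}, 2021.

\bibitem{Lin} Lin, F., A remark on taut foliations using Floer homology, \emph{preprint}, 2023.

\bibitem{LOT} Lipshitz, R., Ozsv\'ath, P., Thurston, D., Bordered Heegaard Floer homology, \emph{Mem. Amer. Math. Soc.} 254 (2018).

\bibitem{LOT-mor} Lipshitz, R., Ozsv\'ath, P., Thurston, D., Heegaard Floer homology as morphism spaces, \emph{Quantum Topol.} 2 (2011).

\bibitem{LOSS} Lisca, P., Ozsv\'ath, P., Stipsicz, A., Szab\'o, Z., Heegaard Floer invariants of Legendrian knots in contact three-manifolds, \emph{J. Eur. Math. Soc.} 11 (2009).

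\bibitem{LS-Seifert} Lisca, P., Stipsicz, A., On the existence of tight contact structures on Seifert fibered 3-manifolds, \emph{Duke Math. J.} 148 (2009).

\bibitem{LS-transverse} Lisca, P., Stipsicz, A., Contact surgery and transverse invariants, \emph{J. Topol.} 4 (2011).

\bibitem{Lutz} Lutz, R., Structures de contact sur les fibr\'es principaux en cercles de dimension trois, \emph{Ann. Inst. Fourier} 27 (1977).

\bibitem{MT} Mark, T., Tosun, B., Naturality of Heegaard Floer invariants under positive rational contact surgery, \emph{J. Differential Geom.} 110 (2018).

\bibitem{MV} Min, H., Varvarezos, K., On contact invariants in bordered Floer homology, \emph{preprint}, 2024.

\bibitem{NW} Ni, Y., Wu, Z., Heegaard Floer correction terms and rational genus bounds, \emph{Adv. Math.} 267 (2014).

\bibitem{OS-genus} Ozsv\'ath, P., Szab\'o, Z., Holomorphic disks and genus bounds, \emph{Geom. Topol.} 8 (2004).

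\bibitem{OS-contact} Ozsv\'ath, P., Szab\'o, Z., Heegaard Floer homology and contact structures, \emph{Duke Math. J.} 129 (2005).

\bibitem{RR} Rasmussen, J., Rasmussen, S., Floer simple manifolds and L-space intervals, \emph{Adv. Math.} 322 (2017).

\bibitem{Sarkar} Sarkar, S., Moving basepoints and the induced automorphisms of link Floer homology, \emph{Algebr. Geom. Topol.} 15 (2015).

\bibitem{SV} Stipsicz, A., V\'ertesi, V., On invariants for Legendrian knots, \emph{Pacific J. Math.} 239 (2009).

\bibitem{Wan} Wan, S., Naturality of Legendrian LOSS invariant under positive contact surgery, \emph{preprint}.

\bibitem{Zemke} Zemke, I., Quasistabilization and basepoint moving maps in link Floer homology, \emph{Algebr. Geom. Topol.} 17 (2017).

\end{thebibliography}
\end{document}
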